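\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\ba}{\bar a}
\newcommand{\sM}{\mathsf M}
\newcommand{\sO}{\mathsf O}
\newcommand{\sC}{\mathsf C}
\newcommand{\proofof}[1]{\par\bigskip\noindent\textbf{Proof of #1.}\quad}

\begin{document}

\title{\bfseries Maximal Matching in Quantum Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of rounds that a network of quantum computers needs to
find a maximal matching, by looking at the law of its output on infinite
trees. For algorithms that never err, the answer on large two-coloured graphs
of degree $\Delta$ is exactly $2\Delta-1$, as it is classically. The previous
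quantum lower bound was $\Omega(\log\Delta/\log\log\Delta)$. Our bound also
holds for algorithms that may err, if each message carries a bounded number of
qubits besides unlimited classical data. Tight bounds for maximal independent
sets and sinkless orientations follow in the errorless case.

\medskip\noindent\textbf{Keywords:} quantum-LOCAL model, maximal matching,
round elimination, finite dependence
\end{abstract}

\section{Introduction}

A distributed graph algorithm is run by the vertices of a graph, which exchange
messages with their neighbours during a number of rounds and then each announce
a part of the solution. Two general methods show that many rounds are
necessary. Indistinguishability arguments compare graphs that look the same
locally~\cite{KMW}. Round elimination turns an algorithm into a faster
algorithm for a related problem, until no round is left~\cite{LLL,Brandt}. The
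first method also applies when the vertices are quantum computers~\cite{GKM}.
The second does not, since it lets a vertex simulate its neighbours from a copy
of their data. In this paper we carry out round elimination for quantum
algorithms, on the problem of maximal matching.

Consider graphs of maximum degree $\Delta$, properly coloured in white and
black. A maximal matching is found in $2\Delta-1$ rounds if each black vertex
proposes to its neighbours one after another~\cite{HKP}. Balliu, Brandt,
Hirvonen, Olivetti, Rabie and Suomela proved that classical algorithms need
$\Omega(\Delta)$ rounds~\cite{BBHORS}, and Brandt and Olivetti obtained the
exact value~\cite{BO}. Whether a linear bound holds for quantum algorithms has
remained open. There is a serious reason for doubt: the iterated GHZ problem
has a lower bound $\Omega(\Delta)$ by round elimination, and yet a quantum
network solves it in a constant number of rounds, without error~\cite{GHZ}. To
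our knowledge the best quantum lower bound for matching in terms of $\Delta$,
with or without errors, is $\Omega(\log\Delta/\log\log\Delta)$
\cite{KMW,LP}.

We settle the question for \emph{exact} algorithms, those that are correct with
probability~$1$: they need $2\Delta-1$ rounds, however many qubits they use. We
also settle it for algorithms that may err, when the number of qubits per
message does not grow with the size of the network. This second class allows
unlimited classical communication, so it contains all classical randomized
algorithms. We do not settle the remaining case, in which errors and a growing
number of qubits are both allowed.

Our plan has a parallel in the work of Abbes and Mairesse on uniform generation of
traces~\cite{AM}. Faced with distributions on finite objects that do not fit
together, they pass to a measure on infinite objects, which is described by its
cylinders and factorizes over independent parts. They realize this measure with
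a finite set of states, and then return to finite objects. We take three
similar steps, although no trace monoid will appear. First, trees with $n$
vertices are not closed under gluing, so we replace an algorithm by its law on
infinite trees. Second, we realize this law by attaching a finite-dimensional
space of states to each edge. Subspaces then take the place of the local views
of the classical proof, and a round is removed by passing to a subspace on one
side of the edge and to a quotient on the other. Last, we return to finite
networks.

What makes this work for matching is that only three subspaces have to be
followed, and two of them are nested. The modular law then does the job of the
classical case analysis. The same argument, with a single subspace, shows that
exact algorithms need $\Omega(\log n)$ rounds for sinkless orientation, the
basic hard instance of the distributed Lov\'asz local lemma. This is tight. The
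best bound we know of is $2^{\Omega(\log^*n)}$, due to Brandt and G\"ottlicher,
and it applies in much stronger models that allow errors~\cite{BG}.

The closest earlier results concern colouring. Schramm showed that a stationary
finitely dependent colouring of $\mathbb Z$ is never a function of a finite
Markov chain (see~\cite{HL}). Coiteux-Roy \emph{et al.} proved a lower bound
for exact quantum colouring of anonymous cycles~\cite{exact}; further quantum
lower bounds for colouring are in~\cite{GL,FMZ}, and a quantum advantage for
symmetry breaking is obtained in~\cite{FLS}. Our state spaces are the usual
Hankel spaces of a series on trees~\cite{Fliess,BR}. The thresholds that we
track imitate the families of problems in~\cite{BBHORS,BO}, and identifiers are
handled with a support graph, as in~\cite{simple,supported}.

We begin in \S\,\ref{sec:warm} with algorithms that do not communicate at all.
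Laws on infinite trees and the elimination of rounds are the subject of
\S\,\ref{sec:laws}. The consequences for finite networks are drawn in
\S\,\ref{sec:finite}. Proofs are collected in the appendix.

\section{Warm-up: algorithms without communication}
\label{sec:warm}

\paragraph{Networks and algorithms.}
Fix $\Delta\geq2$. A \emph{network} is a graph with $n$ vertices and maximum
degree at most $\Delta$, properly coloured in white and black, with distinct
identifiers in $\{1,\ldots,n\}$. A vertex knows $n$, $\Delta$, its identifier,
its colour and its degree. It refers to its edges by port numbers; we always
number the ports in increasing order of the neighbours' identifiers.

An algorithm with $T$ rounds has steps $0,1,\ldots,T$. At each step, every
vertex applies a quantum instrument to its memory and to the registers it has
just received. Except at step $T$, it then sends a register through each port.
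All registers have finite dimension, on which no bound is imposed, and no
entanglement is shared at the start. After step $T$, each white vertex outputs
a set of incident edges, which we call \emph{selected}.

The output is a \emph{maximal matching} if two conditions hold. At a white
vertex, at most one edge is selected. At a black vertex, at most one edge is
selected, and if there is none then every neighbour selects some edge. The
output is a \emph{sinkless orientation} if, directing the selected edges from
white to black and the others from black to white, every vertex of degree
$\Delta$ has an outgoing edge.

\paragraph{The support.}
Let $S$ be a finite $(2\Delta+1)$-regular bipartite graph, with white and black
vertices. Its vertices are called \emph{names} and will serve as identifiers.
An \emph{arc} $a$ is an edge of $S$ with a direction, and $\ba$ is the reverse
arc. All our contradictions come from the following count.

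\begin{lemma}\label{lem:count}
Let $\sM,\sO,\sC$ be sets of arcs such that, for every arc $a$,
\[
a\in\sM\iff\ba\notin\sO,\qquad\qquad a\in\sC\iff\ba\notin\sC .
\]
Then some name is entered by two arcs of\/ $\sM$, or by $\Delta$ arcs of\/
$\sO\cap\sC$.
\end{lemma}

Consider a matching algorithm with no round, run by a white name on any
$\Delta$ of its edges. Put an arc leaving this name in $\sM$ if its edge may be
selected, in $\sO$ if it may be present and not selected, and in $\sC$ if it
may be present while nothing is selected. Extend the three sets to the reverse
arcs by the rules of Lemma~\ref{lem:count}.

At a black name, the two alternatives of the lemma give either two selected
edges, or an unmatched vertex with unmatched neighbours. At a white name, they
give either two edges that are always selected, or a set of $\Delta$ edges on
which no output is possible. So the algorithm cannot be exact. For algorithms
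that communicate, each of the three sets will become a subspace.

\section{Laws at infinity and their state spaces}
\label{sec:laws}

\paragraph{Trees over the support. Cylinders.}
An \emph{$S$-tree} is an infinite $\Delta$-regular tree whose vertices carry
names, so that the neighbours of a vertex named $x$ carry distinct names
adjacent to $x$ in $S$. Vertices inherit the colours of their names. A
\emph{cylinder} prescribes the outputs of finitely many white vertices, which
are said to be \emph{observed}.

\begin{definition}\label{def:law}
A \emph{law of range $T$} assigns to each $S$-tree a probability measure on the
outputs of its white vertices, with two properties.
\begin{enumerate}
\item The probability of a cylinder is determined by the cylinder and by the
edges having an endpoint within distance $T$ of an observed vertex, together
with the names of their endpoints.
\item Two cylinders whose observed sets are at distance more than $2T$ are
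independent.
\end{enumerate}
The law \emph{solves} a problem if the output is almost surely a solution, on
every $S$-tree.
\end{definition}

\paragraph{Branches. Rank.}
Cut an edge of an $S$-tree whose endpoints are named $x$ and $y$, and keep the
half rooted at the endpoint named $x$. This half, together with a cylinder on
it, is a \emph{branch} over the arc $a=(x,y)$. Its \emph{depth} is the distance
from the root to the nearest observed vertex. A branch with no observed vertex
is \emph{blank} and has infinite depth.

A branch $\alpha$ over $a$ and a branch $\beta$ over $\ba$ can be glued into an
$S$-tree. We write $\langle\alpha,\beta\rangle$ for the probability that both
cylinders occur in this tree. The \emph{rank} of the law is the largest rank,
over all arcs, of the infinite matrix $(\langle\alpha,\beta\rangle)$.

\begin{proposition}\label{prop:law}
An algorithm with $T$ rounds, run on $S$-trees with names in place of
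identifiers, defines a law of range $T$. If its messages have dimension at most
$q$, this law has rank at most $q^{4T}$.
\end{proposition}

\paragraph{Realization of a law of finite rank.}
Fix a law of range $T$ and of finite rank, and an integer $r\geq0$, the
\emph{level}. Take the formal real combinations of branches over $a$ of depth
at least $r$. Let $V_a^r$ be their quotient by the combinations that pair to
zero with every branch over $\ba$ of depth at least $r$. The spaces $V_a^r$ and
$V_{\ba}^r$ have finite dimension and are dual to each other. For a subspace
$A$ of one of them, $A^\perp$ denotes its annihilator in the other.

A \emph{star} is a set $F$ of $\Delta$ arcs entering the same name, and its
colour is the colour of that name. Given a branch $\alpha_a$ over each
$a\in F$, attach these branches to a new, unobserved vertex carrying that name.
Let $\Phi_F\bigl((\alpha_a)_{a\in F}\bigr)$ be the probability that all their
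cylinders occur. Finally, say that white is the \emph{active} colour at even
levels and black at odd levels. An arc is active if it leaves a name of the
active colour.

\begin{proposition}\label{prop:real}
\begin{enumerate}
\item At each level $r$, the function $\Phi_F$ induces a multilinear form on
$\prod_{a\in F}V_a^r$.
\item If $a$ is active at level $r$, then $V_a^{r+1}$ is a subspace $U_a$ of\/
$V_a^r$, and $V_{\ba}^{r+1}=V_{\ba}^r/U_a^\perp$. The forms at level $r+1$ are
obtained from those at level $r$ by passing to the quotient for stars of the
active colour, and by restriction for the other stars.
\item Each space $V_a^T$ has dimension $1$. It is spanned by a vector $\pi_a$
which is the class of every blank branch, and
$\Phi_F\bigl((\pi_a)_{a\in F}\bigr)=1$.
\end{enumerate}
\end{proposition}

\paragraph{Markings.}
Above level $0$, the outputs near an edge are no longer observed. We keep the
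following record of the constraints that they satisfy.

\begin{definition}\label{def:mark}
A \emph{marking} at level $r$ consists of subspaces $M_a,O_a,C_a$ of\/ $V_a^r$
for every arc $a$, and of a positive integer \emph{threshold} for each of the
two colours. We require
\begin{equation}\label{eq:dual}
M_{\ba}=O_a^\perp,\qquad O_{\ba}=M_a^\perp,\qquad C_{\ba}=C_a^\perp .
\end{equation}
For every star $F$, whose colour has threshold $s$, we also require that
$\Phi_F\bigl((u_a)_{a\in F}\bigr)=0$ in each of the following cases:
\begin{enumerate}
\item[\upshape(i)] $u_a\in M_a$ for at least two arcs $a\in F$;
\item[\upshape(ii)] $u_a\in O_a$ for all $a\in F$, and $u_a\in C_a$ for at
least $s$ of them.
\end{enumerate}
\end{definition}

The definition is symmetric in the two colours. By \eqref{eq:dual}, it is
enough to give the subspaces on one arc of each edge, and the inclusions
$M_a\subseteq C_a$ and $C_{\ba}\subseteq O_{\ba}$ are equivalent.

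\begin{lemma}\label{lem:start}
If the law solves maximal matching, there is a marking at level $0$ with both
thresholds equal to $1$, and with $C_a\subseteq O_a$ on active arcs. If it
solves sinkless orientation, there is a marking at level $0$ with both
thresholds equal to $\Delta$, and with $M_a=0$ and $O_a=V_a^0$ on all arcs.
\end{lemma}

\paragraph{Elimination of one round.}
Two operations take a marking to the next level. The first one changes the
position of $C_a$, at the price of one unit of threshold.

\begin{lemma}\label{lem:enlarge}
Consider a marking with $C_a\subseteq O_a$ on active arcs. Replace $C_a$ by
$M_a+C_a$ on these arcs, and add $1$ to the threshold of the inactive colour.
The result is a marking at the same level.
\end{lemma}

The second one costs nothing, once $C_a$ is in its new position.

\begin{lemma}\label{lem:descend}
Consider a marking at level $r$ with $M_a\subseteq C_a$ on active arcs.
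Intersect $M_a$, $O_a$ and $C_a$ with $U_a$ on these arcs. The result is a
marking at level $r+1$, with the same thresholds.
\end{lemma}

After both operations, the inclusion needed by Lemma~\ref{lem:enlarge} holds on
the reverse arcs, which are now the active ones. We can therefore repeat them
up to level $T$. There the subspaces are just sets of arcs, and we are back in
the situation of \S\,\ref{sec:warm}.

\begin{theorem}\label{thm:law}
A law of finite rank that solves maximal matching has range at least
$2\Delta-1$. No law of finite rank solves sinkless orientation, whatever its
range.
\end{theorem}

\section{Lower bounds for finite networks}
\label{sec:finite}

An algorithm is only guaranteed to work on finite networks with distinct
identifiers, whereas names repeat in an $S$-tree. If $S$ has large girth,
however, each violation of a constraint can already be seen in a finite
network.

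\paragraph{Exact algorithms.}
An event of probability zero stays impossible whatever else is observed, at any
distance. So an exact algorithm gives a law that solves the same problem, and
Theorem~\ref{thm:law} applies.

\begin{theorem}\label{thm:exact}
Let $\Delta\geq2$. An exact quantum algorithm that finds a maximal matching in
$T$ rounds, on all two-coloured trees with $n$ vertices and maximum degree at
most $\Delta$, satisfies
\[
T\;\geq\;\min\Bigl\{\,2\Delta-1,\ \tfrac12\bigl(\log_{2\Delta}n-5\bigr)\Bigr\}.
\]
For $n\geq(2\Delta)^{4\Delta+1}$, the least possible number of rounds is
exactly $2\Delta-1$.
\end{theorem}

Taking $\Delta$ of order $\log n/\log\log n$ gives a bound
$\Omega(\log n/\log\log n)$ on trees, which deterministic classical algorithms
attain~\cite{BE}.

\begin{theorem}\label{thm:sink}
Let $\Delta\geq3$. An exact quantum algorithm that finds a sinkless orientation
on the same trees needs at least $\frac12(\log_{2\Delta}n-5)$ rounds.
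\end{theorem}

For fixed $\Delta$, this matches the deterministic bound $O(\log n)$ of Ghaffari
and Su~\cite{GS}. The classical reductions of~\cite{BBHORS,CHLPU} give two more
consequences.

\begin{corollary}\label{cor:mis}
Let $\Delta\geq3$ and $n\geq3$. An exact quantum algorithm needs at least
$\frac18\min\{\Delta,\log_\Delta n\}-3$ rounds to find a maximal independent
set in (uncoloured) graphs with $n$ vertices, maximum degree at most $\Delta$
and identifiers in $\{1,\ldots,n^3\}$. It needs at least
$\frac12(\log_{2\Delta}n-5)$ rounds to colour the edges of trees properly with
$2\Delta-2$ colours.
\end{corollary}

The linear dependence on $\Delta$ is optimal, since a maximal independent set
can be found in $O(\Delta+\log^*n)$ rounds~\cite{BEK}.

\paragraph{Algorithms that may err.}
Now let each message consist of a classical part, of any finite length, and of
at most $b$ qubits. The algorithm may depend on $n$, but $b$ does not. Long
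classical messages can make the rank large. We show that they can be shortened,
on $S$-trees, without increasing the total error. A bound on the rank is
preserved under weak limits, so Theorem~\ref{thm:law} applies once more.

\begin{theorem}\label{thm:error}
For all $\Delta\geq2$ and $b\geq0$, there are $c>0$ and $n_0$ with the
following property. Let $n\geq n_0$, and consider an algorithm with at most
$2\Delta-2$ rounds and at most $b$ qubits per message. Then there is a
two-coloured tree with $n$ vertices and maximum degree at most $\Delta$ on
which it finds a maximal matching with probability at most $e^{-cn}$.
\end{theorem}

\paragraph{The remaining case.}
If $b$ grows with $n$, the limiting law may have infinite rank. Our proof then
breaks down at a definite place. Lemma~\ref{lem:descend} relies on the identity
$(A\cap U)^\perp=A^\perp+U^\perp$. In infinite dimension one has to take
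closures in this identity, and the proof of Lemma~\ref{lem:enlarge} does not
apply to the closure of $M_a+C_a$. We do not know whether
Theorem~\ref{thm:law} holds for matching without the assumption on the rank. In
any case, a quantum algorithm that saves even one round on the proposal
algorithm, for all large $n$, must both make errors and use more and more
qubits per message.

\clearpage
\section*{Appendix: proofs}

\proofof{Lemma~\ref{lem:count}}
Let $N$ be the number of names, so that $S$ has $(2\Delta+1)N/2$ edges. Assume
that no name is entered by two arcs of $\sM$. Then at most $N$ edges carry an
arc of $\sM$. Each remaining edge has both its arcs in $\sO$, and one of them
in $\sC$. Hence
\[
|\sO\cap\sC|\geq(2\Delta-1)N/2>(\Delta-1)N,
\]
and some name is entered by $\Delta$ arcs of $\sO\cap\sC$.\qed

\proofof{Proposition~\ref{prop:law}}
On an $S$-tree the algorithm is a quantum circuit with $T+1$ layers. Given a
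cylinder, keep the operations in the backward light cone of the observed
outputs. They form a finite circuit, located at vertices within distance $T$ of
the observed ones. Enlarging this circuit does not change the probability of
the cylinder, because the added operations preserve the trace when their
outcomes are ignored. The cylinder probabilities are therefore well defined and
consistent, and Kolmogorov's theorem gives a measure.

The operations of a vertex depend only on its name, and its ports are
determined by the names of its neighbours. This is property~1 of
Definition~\ref{def:law}. Observed sets at distance more than $2T$ have
disjoint light cones, which gives property~2.

Now glue branches $\alpha$ and $\beta$ along an edge. In all, $2T$ registers
cross this edge, and we may assume that each has dimension $q$. Keep the
backward light cones of these registers and of the observed outputs. The part
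of this circuit lying in $\alpha$ depends only on $\alpha$, and likewise for
$\beta$. In terms of the matrix units $E_{ij}$, the identity map on a register
is
\[
\rho\longmapsto\sum_{i,j=1}^q\operatorname{tr}(E_{ji}\,\rho)\,E_{ij}.
\]
Substitute this expression for each crossing register. In each of the $q^{4T}$
resulting terms the two sides are disconnected, so that
\[
\langle\alpha,\beta\rangle=\sum_{k=1}^{q^{4T}}f_k(\alpha)\,g_k(\beta)
\]
for some complex functions $f_k$ and $g_k$. The rank of a real matrix is the
same over $\mathbb R$ and over $\mathbb C$, so it is at most $q^{4T}$.\qed

\proofof{Proposition~\ref{prop:real}}
1.~Extend $\Phi_F$ multilinearly to formal combinations of branches of depth at
least $r$. Fix $a\in F$ and fix branches over the other arcs of $F$. Attached
to the central vertex, these form a branch $\beta$ over $\ba$, of depth at
least $r+1$. The value of $\Phi_F$ on a branch $\alpha$ over $a$ is then
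$\langle\alpha,\beta\rangle$. So $\Phi_F$ vanishes whenever one of its
arguments is zero in $V_a^r$.

2.~Only white vertices are observed. A finite depth is thus even if the root is
white, and odd if it is black. Consequently, if $a$ is active at level $r$, no
branch over $\ba$ has depth exactly $r$, and the same branches over $\ba$ are
used at levels $r$ and $r+1$.

It follows that a combination of branches over $a$ of depth at least $r+1$ is
zero in $V_a^{r+1}$ if and only if it is zero in $V_a^r$. Hence $V_a^{r+1}$ is
a subspace $U_a$ of $V_a^r$. A combination of branches over $\ba$ is zero in
$V_{\ba}^{r+1}$ if and only if it annihilates $U_a$, which gives
$V_{\ba}^{r+1}=V_{\ba}^r/U_a^\perp$. Active arcs enter the stars of the
inactive colour, and their reverses enter the stars of the active colour. The
claim on the forms follows, since at both levels they are given on branches by
the same probabilities.

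3.~Let $\alpha$ have depth at least $T$. By property~1, its cylinder has the
same probability $m(\alpha)$ in every $S$-tree obtained by gluing. If $\beta$
also has depth at least $T$, the two observed sets are at distance at least
$2T+1$, so $\langle\alpha,\beta\rangle=m(\alpha)m(\beta)$ by property~2. Blank
branches have $m=1$. They therefore share one nonzero class $\pi_a$, and the
class of $\alpha$ is $m(\alpha)\pi_a$. On blank branches, $\Phi_F$ is the
probability of the sure event.\qed

\proofof{Lemma~\ref{lem:start}}
At level $0$ the active arcs are those leaving white names. We define the
subspaces on these arcs, and on the reverse arcs by \eqref{eq:dual}.

We first make a remark on a white star, which we write as
$F=\{\ba:a\in F'\}$ with $F'$ a set of active arcs. Represent the arguments
$u_{\ba}$ by formal combinations of branches. Splitting according to the output
$X\subseteq F'$ of the central vertex gives
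\begin{equation}\label{eq:split}
\Phi_F(u)=\sum_{X\subseteq F'}\Phi_F^X(u).
\end{equation}
For any $a\in F'$, we can attach the arguments other than $u_{\ba}$ to the
central vertex, and obtain
\begin{equation}\label{eq:leg}
\Phi_F^X(u)=\langle v_a^X,u_{\ba}\rangle ,
\end{equation}
where $v_a^X$ is a combination of branches over $a$ whose root is observed with
output $X$. If the output $X$ violates the constraint at a white vertex, then
$\Phi_F^X=0$.

\emph{Maximal matching.} For an active arc $a$, consider the branches over $a$
whose root is observed. Let $M_a$ be spanned by those whose root selects the
edge of $a$. Let $O_a$ be spanned by those whose root does not select it. Let
$C_a$ be spanned by those whose root selects nothing. Clearly
$C_a\subseteq O_a$.

For a black star, it suffices to check (i) and (ii) on the spanning branches.
In case (i), the cylinders prescribe two selected edges at the centre. In case
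(ii) with $s=1$, they prescribe that the centre and one of its neighbours are
both unmatched. Both events have probability zero.

For a white star, we show that every term of \eqref{eq:split} vanishes. We may
assume $|X|\leq1$. In case (i), we have $u_{\ba}\in O_a^\perp$ for two arcs
$a$, and one of them is outside $X$. For this arc $v_a^X\in O_a$, so
\eqref{eq:leg} is zero. In case (ii), all the $u_{\ba}$ lie in $M_a^\perp$, and
one of them lies in $C_a^\perp$. If $X=\{a\}$, apply \eqref{eq:leg} to $a$,
with $v_a^X\in M_a$. If $X=\emptyset$, apply it to the arc with
$u_{\ba}\in C_a^\perp$, for which $v_a^X\in C_a$.

\emph{Sinkless orientation.} Put $M_a=0$ and $O_a=V_a^0$ on all arcs. This
agrees with \eqref{eq:dual} and makes (i) trivial. For an active arc $a$, let
$C_a$ be spanned by the branches whose root is observed and selects the edge of
$a$. For a black star, case (ii) with $s=\Delta$ prescribes a sink at the
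centre, which has probability zero. For a white star, case (ii) means that
$u_{\ba}\in C_a^\perp$ for all $a\in F'$. The term $X=\emptyset$ of
\eqref{eq:split} is zero, since this output is a sink. Any other term is zero
by \eqref{eq:leg}, applied to some $a\in X$.\qed

\proofof{Lemma~\ref{lem:enlarge}}
Condition (i) is not affected. If $a$ is active, $C_{\ba}$ is replaced by
$(M_a+C_a)^\perp$, which is smaller. So (ii) persists for the stars of the
active colour.

Let $F$ be a star of the inactive colour, whose old threshold is $s$. All its
arcs are active. Suppose that $u_a\in O_a$ for all $a\in F$, and that
$u_a\in M_a+C_a$ for $s+1$ of these arcs. For each of the latter, write
\[
u_a=m_a+c_a,\qquad m_a\in M_a,\quad c_a\in C_a .
\]
Since $u_a$ and $c_a$ belong to $O_a$, so does $m_a$. Expand $\Phi_F(u)$ into
$2^{s+1}$ terms. A term containing at least two of the $m_a$ vanishes by (i).
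Any other term contains at least $s$ of the $c_a$ and has all its arguments in
the spaces $O_a$, so it vanishes by (ii).\qed

\proofof{Lemma~\ref{lem:descend}}
We use Proposition~\ref{prop:real}(2). For a star of the inactive colour, both
the form and the subspaces are restricted, so (i) and (ii) persist.

Let $a$ be active and let $A$ be a subspace of $V_a^r$. In finite dimension,
\[
(A\cap U_a)^\perp=A^\perp+U_a^\perp .
\]
So the annihilator of $A\cap U_a$ in $V_{\ba}^{r+1}=V_{\ba}^r/U_a^\perp$ is the
image of $A^\perp$. In other words, the new subspaces on $\ba$ prescribed by
\eqref{eq:dual} are the images of the old $M_{\ba}$, $O_{\ba}$ and $C_{\ba}$.

Consider a star of the active colour. Its form at level $r+1$ can be computed
on arbitrary lifts of the arguments to level $r$. In case (i), lift the two
distinguished arguments into the spaces $M_{\ba}$. In case (ii), lift the $s$
distinguished arguments into the spaces $C_{\ba}$, and the others into the
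spaces $O_{\ba}$. The hypothesis $M_a\subseteq C_a$ gives
$C_{\ba}\subseteq O_{\ba}$, so all these lifts lie in the spaces $O_{\ba}$. In
both cases the form at level $r$ vanishes on the lifts.\qed

\proofof{Theorem~\ref{thm:law}}
Let the law have range $T$. We first observe that no marking at level $T$ has
both thresholds at most $\Delta$. Indeed, given such a marking, let $\sM$,
$\sO$ and $\sC$ be the sets of arcs on which $M_a$, $O_a$ and $C_a$,
respectively, contain $\pi_a$. The spaces $V_a^T$ have dimension $1$, so
\eqref{eq:dual} gives the hypothesis of Lemma~\ref{lem:count}. That lemma
yields a star $F$ for which $(\pi_a)_{a\in F}$ falls under case (i) or case
(ii); in the first alternative, complete the two arcs to a star arbitrarily.
Then $\Phi_F\bigl((\pi_a)_{a\in F}\bigr)=0$, which contradicts
Proposition~\ref{prop:real}(3).

Suppose that the law solves maximal matching. We claim that at each level $r$
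there is a marking with $C_a\subseteq O_a$ on active arcs, with black threshold
$1+\lceil r/2\rceil$ and white threshold $1+\lfloor r/2\rfloor$. For $r=0$ this
is Lemma~\ref{lem:start}. Given the marking at level $r$, apply
Lemma~\ref{lem:enlarge}, which ensures $M_a\subseteq C_a$ on active arcs, and
then Lemma~\ref{lem:descend}. The inclusion survives intersection with $U_a$.
It is equivalent to $C_{\ba}\subseteq O_{\ba}$, and the arcs $\ba$ are the
active ones at level $r+1$. The black threshold has increased if $r$ is even,
and the white one if $r$ is odd. This proves the claim. If $T\leq2\Delta-2$,
both thresholds at level $T$ are at most $\Delta$, which is impossible.

Suppose that the law solves sinkless orientation, and start from the second
marking of Lemma~\ref{lem:start}. Since $M_a=0$ on all arcs,
Lemma~\ref{lem:descend} applies, and the new marking again has $M_a=0$ on all
arcs. After $T$ applications we reach level $T$ with both thresholds equal to
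$\Delta$, which is impossible.\qed

\proofof{Theorems~\ref{thm:exact} and~\ref{thm:sink}}
By a theorem of Erd\H{o}s and Sachs~\cite{ES}, for $D\geq5$ and $g\geq3$ there
is a $D$-regular graph of girth at least $g$ with at most $8(D-1)^{g-2}$
vertices. Take $D=2\Delta+1$ and $g=2T+5$, and let $S$ be the bipartite double
cover of this graph. Its girth is at least $2T+5$, and its number of vertices
is
\[
N\leq16\,(2\Delta)^{2T+3}\leq(2\Delta)^{2T+5}.
\]

Assume that $n\geq(2\Delta)^{2T+5}$, and identify the names with distinct
identifiers. Call \emph{named ball} a ball of radius $T+2$ in an $S$-tree,
together with its names. A path in an $S$-tree projects to a non-backtracking
walk in $S$. By the girth condition, the names in a named ball are therefore
distinct.

The constraint at a vertex involves the outputs of vertices within distance
$1$.The probability that it is violated depends only on the operations of the
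vertices within distance $T+1$, and hence only on the named ball around the
vertex. Attach a path to a leaf of this ball, using the remaining identifiers.
We obtain a two-coloured tree with $n$ vertices and maximum degree $\Delta$, in
which the violation has the same probability. For an exact algorithm, this
probability is zero.

The law of Proposition~\ref{prop:law} thus solves the problem. Its rank is
finite, because there are finitely many names and all registers have finite
dimension. By Theorem~\ref{thm:law}, this forces $T\geq2\Delta-1$ for maximal
matching, and it cannot happen for sinkless orientation. Otherwise
$n<(2\Delta)^{2T+5}$, that is, $T>\frac12(\log_{2\Delta}n-5)$. This proves both
lower bounds.

If $n\geq(2\Delta)^{4\Delta+1}$, the assumption on $n$ holds for every
$T\leq2\Delta-2$, so $2\Delta-1$ rounds are necessary. They are also
sufficient. In round $2i-1$, each unmatched black vertex proposes through its
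port $i$, if it has one. An unmatched white vertex that receives proposals
selects one of them, and reports its choice in round $2i$. The white outputs
are final after round $2\Delta-1$.\qed

\proofof{Corollary~\ref{cor:mis}}
Put $\Delta'=\lfloor\Delta/2\rfloor+1$, and consider a two-coloured tree with
$n+1$ vertices and maximum degree at most $\Delta'$. Its line graph has $n$
vertices and maximum degree at most $2\Delta'-2\leq\Delta$. Identify an edge by
the pair of its endpoints, which needs $(n+1)^2\leq n^3$ values.

Let each white vertex simulate its incident edges. Two rounds suffice to learn
their identifiers and their neighbours in the line graph. Each round on the
line graph then takes two rounds on the tree, with the black vertices
forwarding the registers. A maximal independent set of the line graph is a
maximal matching of the tree. If the former is found in $T$ rounds,
Theorem~\ref{thm:exact} gives
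\[
2T+2\geq\min\bigl\{2\Delta'-1,\ \tfrac12(\log_{2\Delta'}n-5)\bigr\}.
\]
The first claim follows from $\Delta\leq2\Delta'\leq\Delta^2$.

For the second claim, let the white vertices select their edges of colours
$1,\ldots,\Delta-1$. A vertex of degree $\Delta$ sees $\Delta$ distinct colours
out of $2\Delta-2$, so it has both a selected and an unselected edge. The
orientation is sinkless, and Theorem~\ref{thm:sink} applies.\qed

\proofof{Theorem~\ref{thm:error}}
We may assume that the algorithm has $T=2\Delta-2$ rounds. Fix $S$ as in the
proof of Theorem~\ref{thm:exact}, with $N$ names, and let $K$ be the number of
named balls up to isomorphism. Both numbers depend only on $\Delta$. The
\emph{defect} of a law of range $T$ is the sum, over these $K$ balls, of the
probability that the matching constraint is violated at the centre.

\medskip\noindent\emph{Step 1: for every $R$, there is $\delta>0$ such that
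each law of range $T$ and rank at most $R$ has defect at least $\delta$.}
Otherwise, take a sequence of such laws whose defects tend to $0$. By
property~1 of Definition~\ref{def:law}, each law is determined by countably
many cylinder probabilities. Along a subsequence all of them converge. The
limits are consistent and satisfy properties 1 and~2, so they define a law of
range $T$. Its rank is at most $R$, since all minors of order $R+1$ vanish in
the limit. Its defect is zero, so it solves maximal matching. This contradicts
Theorem~\ref{thm:law}.

\medskip\noindent\emph{Step 2: there is $R=R(\Delta,b)$ such that the algorithm
can be modified on $S$-trees, without increasing its defect, so that its law
has rank at most $R$.}
The \emph{history} of a vertex is the list of its own past outcomes and of the
classical messages it has received. Its instrument is determined by its name
and its history. The classical messages it sends, and its output, are functions
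of its name, its history and the new outcome. By refining the outcomes, we may
assume that each outcome $\omega$ has a single Kraus operator $L_\omega$. The
initial memory is trivial.

We modify the steps $t=0,\ldots,T$ in order, and maintain the following
property. At the start of step $t$, each name has at most $h_t$ possible
histories, and for each of them the memory is supported on a subspace of
dimension at most $d_t$. The numbers $h_t$ and $d_t$ depend only on $\Delta$,
$b$ and $t$, and $h_0=d_0=1$.

Fix a name and a history at step $t$. The instrument acts on a space $H$ of
dimension at most $d=2^{b\Delta}d_t$, made of the memory and the incoming
qubits. Restrict the $L_\omega$ to $H$ and discard those that vanish. The set
\[
\Lambda=\Bigl\{\lambda\geq0\;:\;
\sum_\omega\lambda_\omega L_\omega^*L_\omega=\mathrm{Id}_H\Bigr\}
\]
is a bounded polytope which contains $(1,\ldots,1)$, and it is cut out of the
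nonnegative orthant by at most $d^2$ real linear equations. For each
$\lambda\in\Lambda$, the operators $\sqrt{\lambda_\omega}\,L_\omega$ form an
instrument. A name occurs at most once in a named ball, so the defect is an
affine function of $\lambda$. Choose an extreme point of $\Lambda$ that
minimizes it. The defect does not increase, and at most $d^2$ outcomes remain.
Do this for each name and each history in turn.

After these changes, at most $e_t=N\Delta h_td^2$ different classical messages
can be sent at step $t$. We may thus take $h_{t+1}=h_td^2e_t^{\Delta}$. The
image of $L_\omega$ has dimension at most $d$, and the outgoing qubits have
dimension at most $2^{b\Delta}$. So this image involves a subspace of the new
memory of dimension at most $d_{t+1}=2^{b\Delta}d$. This completes the
induction. Numbering the possible classical messages, we obtain an algorithm on
$S$-trees whose messages have dimension at most $2^b\max_te_t$.
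Proposition~\ref{prop:law} then bounds the rank.

\medskip\noindent\emph{Step 3: many independent failures.}
Let $\delta$ be given by Step~1 for the value $R$ of Step~2. Whichever $N$
identifiers are used as names, the original algorithm has defect at least
$\delta$. So it fails with probability at least $\delta/K$ at the centre of
some named ball.

Choose $k=\lfloor n/(N+1)\rfloor$ disjoint blocks of $N+1$ identifiers, and
take such a ball in each block, leaving one identifier spare. Every ball has at
least two leaves. Arrange the balls in a chain by joining a leaf of each to a
leaf of the next, directly if their colours differ and through the spare
identifier otherwise. Attach all unused identifiers, as a path, to a free leaf
of the last ball. The result is a two-coloured tree with $n$ vertices and
maximum degree $\Delta$.

The failures at the $k$ centres have disjoint light cones, which do not contain
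the leaves of the balls. They are therefore independent, and their
probabilities are unchanged. The algorithm succeeds on this tree with
probability at most $(1-\delta/K)^k$. For $n\geq n_0=N+1$, this is at most
$e^{-cn}$ with $c=\delta/\bigl(2K(N+1)\bigr)$.\qed

\end{document}
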